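\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\QQ}{\mathsf{Q}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the Absorption and Spectral Properties of\\ Random Reactance Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the operator $H=\Pi b\Pi$, where $\Pi$ projects functions on the bonds of $\ZZ^d$, $d\ge2$, onto gradients, and the $b_e$ are bounded i.i.d.\ variables with a H\"older continuous density $\rho$. Its spectrum is the set of resonances of a lossless $LC$ network with random inductances. We first consider the effective conductivity $\sigma(z)$ of the conductances $b_e-z$. We prove that at every $E$ with $\rho(E)>0$, where the conductances take both signs, the limit $\sigma(E+i0)$ exists, is continuous in $E$ and is not real. Thus Dykhne's effect, the absorption of power by a lossless network, occurs in every dimension and does not depend on duality. Then we show that for $d=2$ the operator has no absolutely continuous spectrum at these energies, although on no interval of them is it exponentially localized in the mean. We also prove that waves spread at most diffusively, up to a logarithm if $d=2$.
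\end{abstract}

\section{Introduction}

Homogenization theory assigns an effective conductivity to a random medium whose local conductivities lie in a compact subset of an open half-plane bounded by a line through the origin. Mixtures of inductive and capacitive elements, the usual model of metal--dielectric composites at optical frequencies, are on the border of this condition. When their losses are switched off, the local admittances become purely imaginary and take both signs, and the response is governed by a dense set of resonances. We refer to \cite{Be,Fy,JL,Mi} for background.

\medskip\noindent
Let $\BB$ be the set of bonds of $\ZZ^d$, $d\ge 2$, oriented in the positive coordinate directions. Let $\Pi$ be the orthogonal projection of $l^2(\BB)$ onto the closure $\HH$ of the lattice gradients $\nabla u$ of finitely supported functions. We consider the bounded self-adjoint operator
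\begin{equation}\label{H}
H=\Pi b\Pi
\end{equation}
on $\HH$, where $b$ is the multiplication by i.i.d.\ real random variables $b_e$. Throughout the paper their law has a density $\rho$ which vanishes outside $[-1,1]$ and is H\"older continuous on $\R$, of some order $\alpha\in(0,1)$. We set
\begin{equation}
U=\{E\in\R:\ \rho(E)>0\}.
\end{equation}
If each bond is a unit capacitor in parallel with an inductor $1/b_e$, then Kirchhoff's equations at frequency $\omega$ are $\nabla^*(b-\omega^2)\nabla u=0$, that is, $H\nabla u=\omega^2\nabla u$. An affine change of $b$, which brings its range into $[-1,1]$, produces the same change of $H$. In particular the model has no weak or strong disorder regime.

\medskip\noindent
On the torus $(\ZZ/L\ZZ)^d$ let $\xi$ be the indicator of the bonds in the first direction. For $z\notin[-1,1]$ there is a unique gradient $\nabla u$ such that $(b-z)(\xi+\nabla u)$ is divergence free. Put
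\begin{equation}\label{sL}
\sigma_L(z)=L^{-d}\sum_e\xi_e(b_e-z)(\xi+\nabla u)_e .
\end{equation}
For real $z<-1$ the conductances are uniformly positive, and $\sigma_L(z)$ converges almost surely to a non-random limit \cite{CI}. The limit continues analytically to $\CC\setminus[-1,1]$ and is the effective conductivity $\sigma(z)$. The parameter $\im z>0$ represents the losses, and the absorbed power is proportional to $-\im\sigma(z)$.

\medskip\noindent
It was observed by Dykhne \cite{Dy} that for a self-dual planar mixture of two reactive phases the duality formula gives a dissipative effective medium. Outside such exactly solvable cases the effect is known from numerical work and from effective medium theory \cite{Fy,JL}. The Stieltjes representation of $\sigma$ \cite{Be,GP,Mi} shows that $\sigma(E+i0)$ exists for almost every $E$. It allows this limit to be real almost everywhere, and it says nothing about a given $E$. We know of no general proof that a lossless random network absorbs.

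\medskip\noindent
The nature of the resonances has also been debated, mostly for two-phase media. It was argued in \cite{SSS} that in two dimensions they are Anderson localized, and in \cite{SFB} that those which couple to a uniform field cannot be. Multifractal fields were found in \cite{JL}, and mobility edges were reported in \cite{MCG}. The kernel of $\Pi$ decays as $|x-y|^{-d}$, so Levitov's argument \cite{Le} suggests that the states are critical.

\medskip\noindent
The closest rigorous work is the recent preprint \cite{OAI}, which establishes pure point spectrum for the two-dimensional Anderson model with uniform potential. Its theorem does not apply to the long range operator (\ref{H}), and it does not address absorption. We take three ideas from it: the quadratic form (\ref{En}) below, the formula for its change at one absorber, and the successive replacement of ever rarer absorbers by truncated Cauchy variables. They rest on Lloyd's observation that a Cauchy variable acts on average as an absorbing one \cite{Ll}, and the absorbers play the role of B\"uttiker's probes \cite{Bu}. We add two things. Our absorber is the whole star of bonds at a vertex, and Kirchhoff's law at that vertex makes all local estimates deterministic and uniform in the rest of the network. We also apply the scheme to the averaged resolvent, which then moves only a bounded hyperbolic distance.

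\medskip\noindent
In this paper we first compare a finite reactance network with a network of equal resistors (Section 2). From the comparison we deduce that $\sigma(E+i0)$ exists and is not real for every $E\in U$ and every $d\ge2$, and that no interval in $U$ is exponentially localized in the mean (Section 3). Then we prove that for $d=2$ there is no absolutely continuous spectrum in $U$, and we bound the spreading of waves in all dimensions (Section 4). Some elementary estimates are collected in Section 5. Two questions are not settled here. We do not decide whether the singular spectrum in the plane is continuous, as \cite{Le} suggests. Nor do we treat two-phase laws, or energies at which $\rho$ vanishes.

\section{Generalities}

We fix a compact set $J\subset U$ and put $n=2d$. The letter $C$ denotes positive constants that depend only on $\rho$, $J$ and $d$. Every bond of $\ZZ^d$ has exactly one even endpoint $v$, so $\BB$ is the disjoint union of the stars of the even vertices. We call these stars cells. The gradient $\nabla\delta_v$ equals $\pm1$ on the cell of $v$ and vanishes elsewhere. This is the only geometric fact used in this section.

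\begin{definition}\label{dnet}
A finite network is a finite set $X$, divided into cells of $n$ bonds, together with a subspace of $\CC^X$ which is invariant under complex conjugation and contains, for every cell, a vector equal to $\pm1$ on that cell and to $0$ elsewhere.
\end{definition}

\noindent
In this section $\Pi$ is the orthogonal projection onto that subspace. Let $\eta>0$. A medium is a function $c:X\to\CC$ with $a:=-\im c\ge\eta$. Its Green operator is $G=\Pi(\Pi c\Pi)^{-1}\Pi$, the inverse being taken on the range of $\Pi$. We have
\begin{equation}\label{ward}
G^{T}=G,\qquad \|G\|\le\eta^{-1},\qquad \im G=G^*aG,\qquad \Pi cG=\Pi .
\end{equation}
The third relation shows that $S=1+2ia^{1/2}Ga^{1/2}$ is unitary.

\medskip\noindent
We treat together two real functions $F$ of the medium. Each comes with weights $m_e\ge0$.

\smallskip\noindent
(I) For a real unit vector $\phi$ in the range of $\Pi$ and a number $\tau$ of modulus one,
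\begin{equation}
F=\re(\tau\,\phi^TG\phi),\qquad m_e=|(G\phi)_e|^2 .
\end{equation}
(II) For a real function $f$ on $X$ which is constant on cells,
\begin{equation}\label{En}
F=\En(f):=\frac12\sum_{x,y}a_xa_y|G_{xy}|^2(f_x-f_y)^2,\qquad
m_e=\sum_xa_x|G_{xe}|^2(f_x-f_e)^2 .
\end{equation}
In both cases $F$ is bounded uniformly in $c$, for fixed $\eta$. The sum $N=\sum_ea_em_e$ equals $\im\phi^TG\phi$ in case (I) and $2F$ in case (II). If $c$ is an imaginary constant, then $\En(f)$ equals
\begin{equation}\label{D}
\DD(f):=\frac12\sum_{x,y}\Pi_{xy}^2(f_x-f_y)^2 .
\end{equation}

\begin{lemma}\label{lone}
Fix a bond $e$ and put $u=G\delta_e$, $r=\sum_{x\ne e}a_x|u_x|^2$. Then $u_e\neq0$, and $D=1/u_e$ satisfies
\begin{equation}\label{imD}
-\im D=a_e+r|D|^2,\qquad r\le (4a_e)^{-1}.
\end{equation}
Let primes refer to a medium obtained by adding $\Delta$ to $c_e$, and let $t=\Delta D/(D+\Delta)$. Then
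\begin{equation}\label{dF}
F'-F=\re(t\mu)-|t|^2\beta,\qquad |\mu|\le m_e,\quad 0\le\beta\le rm_e,
\end{equation}
where $\mu$ and $\beta$ do not depend on $\Delta$. Moreover, for any set $Y$ of other bonds in the cell of $e$,
\begin{equation}\label{dm}
m_e'=\Big|\frac{D}{D+\Delta}\Big|^2m_e,\qquad
\sum_{l\in Y}a_lm_l'\le2\sum_{l\in Y}a_lm_l+2r|t|^2m_e .
\end{equation}
\end{lemma}

\noindent\textit{Proof.} We pair the identity $\Pi cu=\Pi\delta_e$ with the vector that Definition \ref{dnet} attaches to the cell of $e$. This gives Kirchhoff's law
\begin{equation}\label{kir}
\sum_{l\in\text{cell}}\pm c_lu_l=\pm1 .
\end{equation}
Hence $u\ne0$, and $\im u_e=a_e|u_e|^2+r>0$ by (\ref{ward}). Both parts of (\ref{imD}) follow.

The resolvent identity yields $G'=G-t\,uu^T$. So the column $e$ of $G$ is multiplied by $D/(D+\Delta)$, and the column $l$ is shifted by $-tu_lu$. For $l$ in the cell of $e$ we have $m_l=\|WG\delta_l\|^2$, where $W=\phi^T$ in case (I), and $W=ha^{1/2}$ with $h=f-f_e$ in case (II). Since $h$ vanishes on the cell, $W$ is not affected by the change. This proves (\ref{dm}).

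In case (I), formula (\ref{dF}) holds with $\mu=-\tau(G\phi)_e^2$ and $\beta=0$. In case (II), (\ref{ward}) gives
\begin{equation}\label{tr}
F=\sum_xh_x^2a_x\im G_{xx}-\sum_{x,y}h_xa_xh_ya_y|G_{xy}|^2 ,
\end{equation}
and $a_e$ does not appear explicitly here, because $h_e=0$. We substitute $G'$ and write $g=ha^{1/2}u$, so that $\|g\|^2=m_e$. The result is (\ref{dF}) with
\[
\mu=i\,g^T\overline{S}g,\qquad \beta=\Big(\sum_xh_xa_x|u_x|^2\Big)^2 .
\]
The bound on $\mu$ follows from the unitarity of $S$, and that on $\beta$ from the Schwarz inequality. \qed

\begin{definition}
A change of $c_e$, possibly random, is $\kappa$-tame if $|\EE t|\le\kappa a_e$ and $r\,\EE|t|^2\le\kappa a_e$.
\end{definition}

\noindent
By Lemma \ref{lone}, a $\kappa$-tame change alters the mean of $F$ by at most $2\kappa a_em_e$. It raises the mean of $\sum_Ya_lm_l$ to at most $2\sum_Ya_lm_l+2\kappa a_em_e$. Suppose now that distinct bonds of one cell are changed one after another, each change being $\kappa$-tame in the medium produced by the previous ones. Let $M=\sum_{e\in\text{cell}}a_em_e$ refer to the initial medium. Then by induction
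\begin{equation}\label{iter}
|\EE F'-F|\le C_\kappa M,\qquad \EE\,a_lm_l'\le C_\kappa M
\end{equation}
for every bond $l$ of the cell that has not been changed. Here $C_\kappa$ depends only on $\kappa$ and $n$.

\medskip\noindent
Denote by $P_\gamma(\lambda)=\gamma/\pi(\lambda^2+\gamma^2)$ the Cauchy density, and by $\|\cdot\|_\alpha$ the H\"older norm, the supremum included.

\begin{lemma}\label{lclose}
Let $c_e=-i(\gamma+\eta)$, $\gamma>0$, be replaced by $\lambda-i\eta$, where $\lambda$ is a real random variable with density $\psi P_\gamma$.
\begin{itemize}
\item[(i)] If $\psi=1$, the change is $1$-tame and $\EE F'\le F$.
\item[(ii)] If $\psi$ is supported in $[-2,2]$, the change is $C\|\psi\|_\alpha$-tame.
\end{itemize}
\end{lemma}

\noindent\textit{Proof.} Here $\Delta=\lambda+i\gamma$. Put $w=-D-i\gamma$. By (\ref{imD}),
\begin{equation}\label{w}
\im w=\eta+r|D|^2,\qquad D+\Delta=\lambda-w,\qquad t=D\,\frac{\lambda+i\gamma}{\lambda-w}.
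\end{equation}
Therefore $\EE|t|^2\le\|\psi\|_\infty\gamma|D|^2/\im w$, and $r\,\EE|t|^2\le\|\psi\|_\infty\gamma$. Next,
\[
\EE t=\frac{\gamma D}{\pi}\int\frac{\psi(\lambda)\,d\lambda}{(\lambda-i\gamma)(\lambda-w)} .
\]
If $\psi=1$ the integral vanishes, since both poles are in the upper half-plane, and (i) follows from (\ref{dF}). In case (ii) let $\Psi(w)=\int\psi(\lambda)(\lambda-w)^{-1}d\lambda$. Then
\[
\EE t=-\frac\gamma\pi\,\frac{w+i\gamma}{w-i\gamma}\,\big(\Psi(w)-\Psi(i\gamma)\big).
\]
The function $\Psi$ is bounded by $C\|\psi\|_\alpha$ in the upper half-plane (Lemma \ref{lA1}). By the Schwarz lemma, $|\EE t|\le C\|\psi\|_\alpha\gamma$. \qed

\medskip\noindent
We pass from bonds to cells. Let $E\in J$. The state of a cell is the $n$-tuple of the numbers $c_e+i\eta$. For the physical medium $c=b-E-i\eta$ the state has the law
\[
\QQ_\infty=(\rho(E+\lambda)\,d\lambda)^{\otimes n}.
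\]
Put $\gamma_j=2^{-j}$, and let $o_j$, $j\ge0$, be the absorbing state $(-i\gamma_j,\dots,-i\gamma_j)$.

Choose $\ell,\rho_0>0$ so that $\rho(E+\lambda)\ge\rho_0$ for $E\in J$ and $|\lambda|\le2\ell$. Fix a Lipschitz function $0\le\chi\le1$ equal to $1$ on $[-\ell,\ell]$ and supported in $[-2\ell,2\ell]$. Fix also $j_0\ge1$ and $\eta_0>0$ with
\begin{equation}\label{j0}
n(\gamma_{j_0}+\eta_0)\le\ell/2 .
\end{equation}
For $j\ge j_0$ we define
\[
Z_j=\int\chi P_{\gamma_j}\,d\lambda,\qquad \nu_j=\big(Z_j^{-1}\chi P_{\gamma_j}\,d\lambda\big)^{\otimes n}.
\]
Note that $1-Z_j\le\gamma_j/\ell\le1/2$.

\begin{lemma}\label{lcell}
Let $0<\eta\le\eta_0$. Fix the medium outside one cell and regard $F$ as a function of the state of that cell. Let $F_j$ and $M_j$ be the values of $F$ and of $M=\sum_{e\in\rm cell}a_em_e$ in the state $o_j$. Then, with $K=10^n$:
\begin{itemize}
\item[(i)] $K^{-1}M_j\le M_{j+1}\le KM_j$ for $j\ge0$;
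\item[(ii)] $|\int F\,d\QQ_\infty-F_0|\le CM_0$, and $|\int F\,d\nu_j-F_j|\le CM_j$ for $j\ge j_0$;
\item[(iii)] $\int F\,d\nu_j-F_j\le C\gamma_jM_j$ for $j\ge j_0$.
\end{itemize}
\end{lemma}

\noindent\textit{Proof.} (i) Change one conductance from $-ia_e$ to $-ia_e'$, where $a_e/2\le a_e'\le2a_e$. By (\ref{imD}), $|D+\Delta|\ge a_e'\ge|\Delta|$. Hence $|D|\le2|D+\Delta|$, $|t|\le2a_e$ and $r|t|^2\le a_e$. Now (\ref{dm}) shows that $M$ is multiplied by at most $10$. We do this for each of the $n$ bonds, in either direction.

(ii) Both bounds follow from Lemma \ref{lclose} and (\ref{iter}). For the first we take $\gamma=1$ and $\psi=\pi(1+\lambda^2)\rho(E+\lambda)$. For the second we take $\gamma=\gamma_j$ and $\psi=\chi/Z_j$.

(iii) In the state $o_j$ all conductances of the cell equal $-ia$, where $a=\gamma_j+\eta$. For any bond $e$ of the cell, (\ref{kir}) implies $\sum_{l\in\text{cell}}|u_l|^2\ge1/(na^2)$. Thus $\im u_e\ge1/(na)$, and by (\ref{j0})
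\begin{equation}\label{Dsmall}
|D|\le na\le\ell/2 ,
\end{equation}
whatever the medium outside the cell. Let $c_e$ be replaced by $\lambda-i\eta$ with a fixed real $\lambda$, $|\lambda|\ge\ell$. Then $|\Delta|\ge2|D|$, so $|t|\le2|D|\le2na$ and $r|t|^2\le n^2a$. This change is therefore $n^2$-tame.

We write $dP$ for the measure $P_{\gamma_j}d\lambda$ and use the identity
\[
\prod_{k=1}^n\chi(\lambda_k)=1-\sum_{k=1}^n(1-\chi(\lambda_k))\prod_{l<k}\chi(\lambda_l).
\]
It gives
\begin{equation}\label{incl}
Z_j^n\int(F-F_j)\,d\nu_j=\int(F-F_j)\,dP^{\otimes n}-\sum_{k=1}^n\int(1-\chi(\lambda_k))\,I_k(\lambda_k)\,dP(\lambda_k),
\end{equation}
where $I_k$ is the integral of $F-F_j$ against $\chi\,dP$ in the variables $l<k$ and against $dP$ in the variables $l>k$. The first term on the right is non-positive, by $n$ applications of Lemma \ref{lclose}(i). In the $k$-th term of the sum we have $|\lambda_k|\ge\ell$. To estimate $I_k$ we change the bond $k$ \emph{first}, which is tame by (\ref{Dsmall}). Then we change the other bonds, which is tame by Lemma \ref{lclose}. Hence $|I_k|\le CM_j$ by (\ref{iter}). Since $\int(1-\chi)\,dP\le\gamma_j/\ell$, assertion (iii) follows. \qed

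\medskip\noindent
We can now prove the comparison on which the rest of the paper is based.

\begin{proposition}\label{pmain}
There are constants $C$ and $\theta>0$ such that the following holds for every finite network with the medium $c=b-E-i\eta$, all $E\in J$ and all $0<\eta'<\eta\le\eta_0$.
\begin{itemize}
\item[(i)] For every real unit vector $\phi$ in the range of $\Pi$, the function $\Phi(E+i\eta)=\EE\,\phi^TG\phi$ satisfies
\begin{gather}
C^{-1}\le\im\Phi(E+i\eta)\le|\Phi(E+i\eta)|\le C,\label{b1}\\
|\Phi(E+i\eta)-\Phi(E+i\eta')|\le C\eta^\theta.\label{b2}
\end{gather}
\item[(ii)] For every real $f$ constant on cells,
\begin{equation}\label{b3}
\EE\,\En(f)\le C\,\DD(f).
\end{equation}
This remains true if the conductances of one cell are replaced by $-i(1+\eta)$.
\end{itemize}
\end{proposition}

\noindent\textit{Proof.} Put $q=(2^{n+4}K)^{-1}$ and $p_j=\rho_0^nq^j$. The density of $\nu_j$ is at most $2^{jn}$ and is supported in $[-2\ell,2\ell]^n$. Hence $\sum_{j\ge j_0}p_j\nu_j\le\QQ_\infty$. Denoting by $[o]$ the unit mass at $o$, we obtain probability measures
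\begin{equation}\label{Qj}
\QQ_j=\QQ_\infty+\sum_{k\ge j}p_k([o_k]-\nu_k),\qquad j\ge j_0 ,
\end{equation}
which tend to $\QQ_\infty$ in total variation.

We give the cells independent states and move their common law along the polygonal path
\[
[o_0]\to\QQ_{j_0}\to\QQ_{j_0+1}\to\cdots .
\]
For the last assertion of (ii), one cell is kept in the state $o_0$ and is omitted from the sums over cells below. On a segment $(1-s)\QQ+s\QQ'$ we have
\begin{equation}\label{der}
\frac{d}{ds}\EE F=\sum_v\EE\int F\,d(\QQ'-\QQ),
\end{equation}
where the integral is over the state of the cell $v$ and the expectation is over the other cells. Let $M_{v,k}$ be the quantity $M_k$ of Lemma \ref{lcell} for the cell $v$. If the current law gives the mass $p$ to $o_k$, then
\begin{equation}\label{share}
p\sum_v\EE M_{v,k}\le\EE N .
\end{equation}

Consider the first segment. By Lemma \ref{lcell}(i) and (ii), the right side of (\ref{der}) is at most
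\[
C\Big(1+\sum_kp_kK^k\Big)\sum_v\EE M_{v,0}\le C\sum_v\EE M_{v,0}.
\]
At every point of this segment one of the states $o_0$, $o_{j_0}$ has mass at least $p_{j_0}/2$. So (\ref{share}) and Lemma \ref{lcell}(i) give
\begin{equation}\label{seg0}
\frac d{ds}\EE F\le C\,\EE N .
\end{equation}
On the segment from $\QQ_j$ to $\QQ_{j+1}$ we have $\QQ'-\QQ=p_j(\nu_j-[o_j])$, while $o_{j+1}$ keeps the mass $p_{j+1}=qp_j$. By Lemma \ref{lcell}(iii) and (i), and by (\ref{share}),
\begin{equation}\label{segj}
\frac d{ds}\EE F\le C\gamma_jp_j\sum_v\EE M_{v,j}\le CKq^{-1}\gamma_j\,\EE N .
\end{equation}
The coefficients of $\EE N$ in (\ref{seg0}) and (\ref{segj}) have a finite sum.

In case (II) we have $N=2F$, and the initial value of $F$ is $\DD(f)$. Gronwall's inequality proves (\ref{b3}).

In case (I) the bounds hold for every $\tau$. They say that the point $\EE\,\phi^TG\phi$ of the upper half-plane has hyperbolic speed at most $C$ on the first segment, and at most $C\gamma_j$ on the segment starting at $\QQ_j$. Its initial position is $i/(1+\eta)$. This proves (\ref{b1}). It also shows that the value $\Phi_j(\eta)$ corresponding to the law $\QQ_j$ satisfies
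\begin{equation}\label{Phij}
|\Phi_j(\eta)|\le C,\qquad |\Phi(E+i\eta)-\Phi_j(\eta)|\le C2^{-j}.
\end{equation}

It remains to prove (\ref{b2}). The law $\QQ_j$ does not depend on $\eta$, so
\[
\Phi_j'(\eta)=i\sum_e\EE(G\phi)_e^2 .
\]
We fix a bond $e$ and the medium outside its cell, and integrate $(G\phi)_e^2$ against each term of (\ref{Qj}). The term $[o_k]$ gives at most $M_k/\gamma_k$ in modulus. For $\nu_k$ we start from $o_k$ and change the other $n-1$ bonds first. After this $\EE m_e\le CM_k/\gamma_k$, by (\ref{iter}). Changing $e$ then multiplies $(G\phi)_e^2$ on average by
\[
D^2\int\frac{\varrho(\lambda)\,d\lambda}{(\lambda-w)^2},\qquad \varrho=Z_k^{-1}\chi P_{\gamma_k},
\]
in the notation of (\ref{w}). Here $|D|\le1+|w|$, $\im w\ge\eta$ and $\|\varrho\|_\alpha\le C\gamma_k^{-2}$. By Lemma \ref{lA1} the factor is at most $C\gamma_k^{-2}\eta^{\alpha-1}$ in modulus. Thus both terms with index $k$ are bounded by $C\eta^{\alpha-1}(8K)^kM_0$. The same argument, started from $o_0$, bounds the term $\QQ_\infty$ by $C\eta^{\alpha-1}M_0$. Since $\sum_kp_k(8K)^k<\infty$, we find from Lemma \ref{lcell}(i), (\ref{share}) and (\ref{Phij}) that
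\[
|\Phi_j'(\eta)|\le C\eta^{\alpha-1}\sum_v\EE M_{v,0}\le C\eta^{\alpha-1}K^jp_j^{-1}\im\Phi_j(\eta)\le C\eta^{\alpha-1}(K/q)^j .
\]
Together with (\ref{Phij}) this bounds the left side of (\ref{b2}) by $C2^{-j}+C\eta^\alpha(K/q)^j$ for every $j\ge j_0$. Optimizing over $j$ gives (\ref{b2}) with $\theta=\alpha\log2/\log(2K/q)$. \qed

\medskip\noindent
\textit{Remarks.} 1) For the Cauchy law, Lemma \ref{lclose}(i) alone would give (\ref{b3}) and an exact formula for $\Phi$. For a bounded law, Lemma \ref{lcell}(ii) loses a constant factor whenever the density of absorbers is halved, and this is not enough as $\eta\to0$. The gain $\gamma_j$ in Lemma \ref{lcell}(iii) makes the losses summable.

\smallskip\noindent
2) The reason for the gain is that one strong bond in an otherwise weak star carries almost no current. The Cauchy tails, which the law of $b$ cannot reproduce, therefore matter only in second order.

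\section{Absorption in the Lossless Limit}

We return to $\ZZ^d$ and write $G(z)=\Pi(H-z)^{-1}\Pi$. Let $\Lambda_L=\{x:|x|_1\le2L\}$. The bonds that meet $\Lambda_L$ are exactly the cells of the even vertices of $\Lambda_L$. With the gradients of functions supported in $\Lambda_L$ they form a finite network. By Lemma \ref{lA2} its projection and its Green operator converge strongly, as $L\to\infty$, to those of $\ZZ^d$.

\begin{theorem}\label{tav}
Let $d\ge2$ and let $\phi\in\HH$ be a real unit vector. Then the mean spectral measure of $H$ in the state $\phi$ has a continuous density on $U$. On a compact set $J\subset U$ this density lies between $C^{-1}$ and $C$, where $C$ does not depend on $\phi$.
\end{theorem}

\noindent\textit{Proof.} We apply Proposition \ref{pmain}(i) in $\Lambda_L$ to the normalized projection of $\phi$ and let $L\to\infty$. By bounded convergence, (\ref{b1}) and (\ref{b2}) hold for $\Phi(z)=\EE\,\phi^TG(z)\phi$. So $\Phi(E+i\eta)$ converges uniformly on $J$ as $\eta\to0$, and the Stieltjes inversion formula finishes the proof. \qed

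\medskip\noindent
The next theorem is our main result on Dykhne's effect.

\begin{theorem}\label{tdy}
Let $d\ge2$. For every $E\in U$ the limit $\sigma(E+i0)$ exists. It is a continuous function of $E$, and
\[
\im\sigma(E+i0)<0 .
\]
For $E$ in a compact set $J\subset U$ and $0<\eta\le\eta_0$ we have
\[
C^{-1}\le-\im\sigma(E+i\eta)\le|\sigma(E+i\eta)|\le C,\qquad
|\sigma(E+i\eta)-\sigma(E+i0)|\le C\eta^\theta .
\]
\end{theorem}

\noindent\textit{Proof.} Let $L\ge4$ be even. The bonds of the torus, with the subspace spanned by $\xi$ and the gradients, form a finite network. Let $\Pi$ and $G$ refer to it for the moment. The field in (\ref{sL}) satisfies
\[
\Pi(b-z)(\xi+\nabla u)=\sigma_L(z)\,\xi ,
\]
and $\xi$ is orthogonal to the gradients. Therefore
\[
1/\sigma_L(z)=\phi^TG\phi,\qquad \phi=L^{-d/2}\xi .
\]
In particular $1/\sigma_L$ is the Stieltjes transform of a probability measure on $[-1,1]$. By the result of \cite{CI} quoted after (\ref{sL}), it converges almost surely at all rational $z<-1$. By Vitali's theorem it converges almost surely on all of $\CC\setminus[-1,1]$, and the limit is the non-random function $1/\sigma$. Hence $\EE(1/\sigma_L(z))\to1/\sigma(z)$, and (\ref{b1}), (\ref{b2}) hold for $\Phi=1/\sigma$. Passing to reciprocals gives the theorem. \qed

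\medskip\noindent
\textit{Remarks.} 1) The theorem says that the measure in the Bergman representation of $\sigma$ has a continuous and strictly positive density on $U$.

\smallskip\noindent
2) Spectral averaging over single bonds bounds the density in Theorem \ref{tav} by $C\|\phi\|_{l^1}^2$. For the uniform field on the torus this is $CL^d$, so it gives no information about $\sigma$.

\medskip\noindent
The lower bound in Theorem \ref{tav} is incompatible with the usual form of Anderson localization. This makes the argument of \cite{SFB} precise, and shows that it applies to every interval of energies.

\begin{theorem}\label{tnl}
Let $d\ge2$, let $I\subset U$ be a compact interval of positive length, and let $x$ be a bond. Then
\[
\sum_y\big|\EE\langle\Pi\delta_y,\mathbf 1_I(H)\Pi\delta_x\rangle\big|=\infty .
\]
In particular the mean eigenfunction correlator on $I$ is not summable.
\end{theorem}

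\noindent\textit{Proof.} By symmetry we may assume that $x$ has the first direction. The operator $A=\EE\,\mathbf 1_I(H)\Pi$ is real, symmetric and translation invariant. Theorem \ref{tav} gives
\[
C^{-1}|I|\,\Pi\le A\le C|I|\,\Pi .
\]
We identify $l^2(\BB)$ with $l^2(\ZZ^d;\CC^d)$ and pass to the Fourier transform. The $(1,1)$ entry of the symbol of $A$ is then bounded above and below by positive multiples of
\[
|e^{ik_1}-1|^2\Big/\sum_{j=1}^d|e^{ik_j}-1|^2 .
\]
If the sum in the theorem were finite, this entry would be continuous in $k$. But the displayed function equals $1$ on the first axis and $0$ on the second, arbitrarily close to $k=0$. \qed

\section{The Spectrum and the Propagation of Waves}

We now use part (ii) of Proposition \ref{pmain}. Let $f$ be finitely supported and constant on cells. The strong convergence in Lemma \ref{lA2} implies that the forms (\ref{D}) of $\Lambda_L$ converge to that of $\ZZ^d$, because
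\[
\DD(f)=\sum_xf_x^2\Pi_{xx}-\sum_{x,y}f_xf_y\Pi_{xy}^2
\]
is a finite sum. By Fatou's lemma, (\ref{b3}) holds on $\ZZ^d$, both for the physical medium and for the medium with one absorbing cell.

\begin{theorem}\label{tac}
Let $d=2$. With probability one $H$ has no absolutely continuous spectrum in $U$. In particular, if $U$ is an interval, the spectrum of $H$ is purely singular.
\end{theorem}

\noindent\textit{Proof.} Let $P$ be the coordinate projection onto the cell of the origin, and let $\Gamma(z)=PG(z)P$. The entries of $G(z)$ are Stieltjes transforms of finite measures. By Fatou's theorem and Fubini's theorem, for almost every $E$ they all have finite limits at $E+i0$ with probability one. Fix such an $E\in U$ and put $z=E+i\eta$.

Let $\widetilde G$ be the Green operator of the medium in which the conductances of this cell are replaced by $-i(1+\eta)$, and let $\widetilde\En$ be the corresponding form (\ref{En}). The two media differ by $\Theta=P(E-b-i)P$, and $\|\Theta\|\le3$. The resolvent identity gives
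\begin{equation}\label{res}
GP=\widetilde GP\,(1+\Theta\Gamma).
\end{equation}
Let $f$ be finitely supported, constant on cells, and equal to $1$ on the cell of the origin. Let $Y$ be its support. Keeping in (\ref{En}) only the pairs with one bond in that cell and the other outside $Y$, we obtain
\[
\eta\,\|\mathbf 1_{Y^c}\widetilde GP\|_{HS}^2\le\widetilde\En(f).
\]
Hence, by (\ref{ward}) and (\ref{res}),
\[
\mathrm{Tr}\,\im\Gamma(z)=\eta\|GP\|_{HS}^2\le\eta\|\mathbf 1_YGP\|_{HS}^2+(1+3\|\Gamma(z)\|)^2\,\widetilde\En(f).
\]
The first term on the right tends to zero with $\eta$, because $Y$ is finite. Fatou's lemma and (\ref{b3}) now yield
\[
\EE\,\frac{\mathrm{Tr}\,\im\Gamma(E+i0)}{(1+3\|\Gamma(E+i0)\|)^2}\le C\,\DD(f).
\]
By Lemma \ref{lA3}(ii) the right side can be made arbitrarily small. So $\im\Gamma(E+i0)=0$ almost surely, for almost every $E\in U$.

By Fubini's theorem, with probability one the spectral measures of the vectors $\Pi\delta_e$, with $e$ in the cell of the origin, have no absolutely continuous part in $U$. By translation invariance the same is true for every bond $e$, and these vectors span $\HH$. Finally, if $U$ is an interval, then the spectrum of $H$ lies in $\overline U$. \qed

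\medskip\noindent
Our last result bounds the spreading of a wave packet. The distance between two bonds is that between their midpoints. Put
\[
\epsilon_2(R)=R^{-2}\log R,\qquad \epsilon_d(R)=R^{-2}\quad(d\ge3).
\]

\begin{theorem}\label{tdiff}
Let $d\ge2$ and $\varphi\in C_0^\infty(U)$. For a bond $x$ put $\psi_t=e^{-itH}\varphi(H)\Pi\delta_x$. There are constants $C_\varphi$ and $T_0$ such that for all $T\ge T_0$ and $R\ge4$
\[
\frac2T\int_0^\infty e^{-2t/T}\,\EE\sum_{|y-x|\ge R}|\psi_t(y)|^2\,dt\le C_\varphi\,T\,\epsilon_d(R).
\]
\end{theorem}

\noindent\textit{Proof.} Choose a compact $J\subset U$ containing the support of $\varphi$ in its interior, and let $\eta=1/T\le\eta_0$. In this proof $C$ may depend on $\varphi$. Let $f$ be finitely supported and constant on cells.

We extend $H$ to $l^2(\BB)$ as $\widehat H=\Pi b\Pi+2(1-\Pi)$. Since $f$ commutes with $b$, we have
\[
\|[f,\widehat H]\|_{HS}^2\le16\|[f,\Pi]\|^2_{HS}=32\,\DD(f).
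\]
For a Lipschitz function $h$ and a bounded self-adjoint $A$ one has $\|[f,h(A)]\|_{HS}\le\mathrm{Lip}(h)\|[f,A]\|_{HS}$ (see \cite{BS}). Thus
\begin{equation}\label{lip}
\|[f,h(\widehat H)]\|_{HS}^2\le32\,\mathrm{Lip}(h)^2\,\DD(f).
\end{equation}
Let $W_t=e^{-it\widehat H}\varphi(\widehat H)$, so that $\psi_t=W_t\delta_x$. By Plancherel's theorem,
\begin{equation}\label{pl}
2\eta\int_0^\infty e^{-2\eta t}\|[f,W_t]\|_{HS}^2\,dt=\frac\eta\pi\int_\R\|[f,\varphi(\widehat H)G(E+i\eta)]\|_{HS}^2\,dE .
\end{equation}

For $E\notin J$ the function $\varphi(\lambda)/(\lambda-E-i\eta)$ has Lipschitz constant at most $C/(1+|E|)$. By (\ref{lip}) these energies contribute at most $C\eta\DD(f)$ to (\ref{pl}). For $E\in J$ we write
\[
[f,\varphi(\widehat H)G]=[f,\varphi(\widehat H)]\,G+\varphi(\widehat H)\,[f,G].
\]
Since $(\eta/\pi)\int GG^*dE=\Pi$, the first term contributes at most $C\DD(f)$. Since $\eta^2\|[f,G]\|_{HS}^2=2\En(f)$, the second contributes at most $C\DD(f)/\eta$ in the mean, by (\ref{b3}). The mean of (\ref{pl}) is therefore at most $CT\DD(f)$.

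Now let $f=(1-2|v|/R)_+$ on the cell of $v$. If a bond $x'$ lies in a cell with $|v|\le R/4$ and $|y-x'|\ge R$, then $f_{x'}-f_y\ge1/2$. There are at least $C^{-1}R^d$ such bonds $x'$, and all bonds are equivalent under the symmetries of the lattice. Hence
\[
\EE\|[f,W_t]\|_{HS}^2\ge C^{-1}R^d\,\EE\sum_{|y-x|\ge R}|\psi_t(y)|^2 .
\]
By Lemma \ref{lA3}(i), $\DD(f)\le CR^d\epsilon_d(R)$, and the theorem follows. \qed

\section{Auxiliary Facts}

\begin{lemma}\label{lA1}
Let $\psi$ be $\alpha$-H\"older on $\R$ and supported in $[-2,2]$, and let $\Psi(w)=\int\psi(\lambda)(\lambda-w)^{-1}d\lambda$. If $0<\eta\le1$ and $\im w\ge\eta$, then
\[
|\Psi(w)|\le C\|\psi\|_\alpha,\qquad (1+|w|)^2|\Psi'(w)|\le C\|\psi\|_\alpha\,\eta^{\alpha-1}.
\]
\end{lemma}

\noindent\textit{Proof.} Both bounds are clear for $|w|\ge4$. Since $\int_\R(\lambda-w)^{-2}d\lambda=0$, we have
\[
|\Psi'(w)|=\Big|\int_\R\frac{\psi(\lambda)-\psi(\re w)}{(\lambda-w)^2}\,d\lambda\Big|\le C\|\psi\|_\alpha(\im w)^{\alpha-1}.
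\]
This proves the second bound for $|w|\le4$. The first follows by integrating $\Psi'$ from $w$ to $w+4i$. \qed

\begin{lemma}\label{lA2}
Let $c$ be a bounded function on $\BB$ with $-\im c\ge\eta>0$. Let $\Pi_L$ and $G_L$ be the projection and the Green operator of $\Lambda_L$, extended by zero to $l^2(\BB)$. Then $\Pi_L\to\Pi$ and $G_L\to\Pi(\Pi c\Pi)^{-1}\Pi$ strongly.
\end{lemma}

\noindent\textit{Proof.} The ranges of $\Pi_L$ increase and their union is dense in $\HH$, so $\Pi_L\to\Pi$. The operators $A_L=\Pi_Lc\Pi_L-i\eta(1-\Pi_L)$ are uniformly bounded, converge strongly, and satisfy $-\im A_L\ge\eta$. Their inverses therefore converge strongly, and $G_L=\Pi_LA_L^{-1}\Pi_L$. \qed

\begin{lemma}\label{lA3}
Let $\DD$ be the form (\ref{D}) on $\ZZ^d$.
\begin{itemize}
\item[(i)] If $R\ge4$ and $f=(1-2|v|/R)_+$ on the cell of $v$, then $\DD(f)\le CR^d\epsilon_d(R)$.
\item[(ii)] If $d=2$, the infimum of $\DD(f)$ over finitely supported $f$ which are constant on cells and equal $1$ on the cell of the origin is zero.
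\end{itemize}
\end{lemma}

\noindent\textit{Proof.} The entries of $\Pi$ are second differences of the lattice Green function, or of the potential kernel if $d=2$. These equal $c_d|x|^{2-d}+O(|x|^{-d})$ and $c_2\log|x|+c_2'+O(|x|^{-2})$ respectively \cite[Theorems 4.3.1 and 4.4.4]{LL}. Hence $|\Pi_{xy}|\le C(1+|x-y|)^{-d}$, and
\begin{equation}\label{Dv}
\DD(f)\le C\sum_{v,v'}\frac{(f_v-f_{v'})^2}{(1+|v-v'|)^{2d}} .
\end{equation}
For the function in (i) the right side is at most
\[
CR^d\sum_v(1+|v|)^{-2d}\min(1,|v|^2/R^2)\le CR^d\epsilon_d(R).
\]

To prove (ii) we identify the even sublattice with $\ZZ^2$. Then (\ref{Dv}) gives
\[
\DD(f)\le C\int_{[-\pi,\pi]^2}\omega(k)|\hat f(k)|^2dk,\qquad \omega(k)=|k|^2\log(10/|k|).
\]
The integral $I_\varepsilon$ of $1/\omega$ over $|k|>\varepsilon$ tends to infinity as $\varepsilon\to0$. Choose $\hat f$ proportional to $\mathbf 1_{|k|>\varepsilon}/\omega$ and normalized by $f_0=1$. This $f$ is real and $\DD(f)\le C/I_\varepsilon$. Since $\DD$ is continuous on $l^2$, we may truncate $f$ to a large finite set. \qed

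\end{document}
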